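# Finding Any Induced Pattern Is as Hard as Finding a Clique of Linear Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much the structure of a fixed $k$-vertex pattern can help in finding it as an induced subgraph. We show that structure changes the optimal exponent by at most a constant factor, whether time is measured in vertices or in edges. For every $k$-vertex pattern, finding an induced copy is at least as hard as finding a clique on $k/16-O(\log^2 k)$ vertices. For almost all patterns, the clique can have $k/2-O(\log^2 k)$ vertices. Earlier reductions gave cliques on about $\sqrt{k}$ and $k/\sqrt{\log k}$ vertices respectively. Our reduction is governed by a new parameter that we call split width. It also shows, unconditionally, that every $k$-vertex pattern needs constant-depth circuits of size $n^{\Omega(k)}$.

## 1 Introduction

Fix a simple graph $G$ on $k$ vertices, the *pattern*. The input is a simple graph $H$, the *host*, with $n$ vertices and $m$ edges. There are two standard meanings of a copy of $G$ in $H$. Both ask for a one-to-one map $\phi:V(G)\to V(H)$.

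1. If $\phi$ sends edges to edges, then $G$ occurs as a *subgraph*.
2. If $\phi$ also sends non-edges to non-edges, then $G$ occurs as an *induced subgraph*. We call such a map an *induced embedding*.

Exhaustive search solves both problems in $O(n^k)$ time. Nešetřil and Poljak [16] reduced them to finding a $k$-clique and lowered the exponent by a constant factor using fast matrix multiplication. Their method treats all patterns alike, so one may hope to do much better for well-structured patterns.

For subgraphs, this hope is justified. Color coding [2] finds a pattern of treewidth $t$ in $\widetilde O(n^{t+1})$ time, however large the fixed number $k$ is.

For induced subgraphs, the known gains are small. Bläser, Komarath and Sreenivasaiah [3] gave $O(n^{k-2})$-time combinatorial algorithms for patterns such as paths. Komarath, Kumar, Mishra and Sethia [10] turned to sparse hosts. Using matched treewidth, they find an induced $C_6$ in $\widetilde O(m^2)$ time and an induced $\overline{P_k}$ in $\widetilde O(m^{\lceil (k-2)/2\rceil})$ time. Agrawal and Komarath [1] continue this work for small patterns. For no family of patterns has structure been shown to improve on the clique exponent by more than a constant factor.

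Floderus, Kowaluk, Lingas and Lundell [9] asked whether some induced patterns are substantially easier than others. We prove that, up to a constant factor in the exponent, none is.

We work in the unit-cost RAM model, in which a word holds a vertex label. The pattern is fixed, so constants in running times may depend on it. Constants in bounds on exponents and clique sizes are absolute. Logarithms are to base $2$.

### 1.1 Connection to clique detection

Since every $k$-vertex pattern reduces to $K_k$, the question is how large a clique reduces to the pattern.

Dalirrooyfard, Vuong and Vassilevska Williams [8] showed that $G$ is at least as hard as its largest clique. Assuming Hadwiger's conjecture, they showed that it is as hard as a clique on $\chi(G)$ vertices. The induced problems for $G$ and its complement $\overline G$ are equivalent, and $\chi(G)\chi(\overline G)\ge k$. This gives a clique on $\sqrt k$ vertices for every pattern.

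Dalirrooyfard and Vassilevska Williams [7] obtained $k^{1/2-o(1)}$ without the conjecture. They also proved that a core, meaning a graph with no homomorphism to a proper subgraph, is as hard as its largest clique minor. This yields $3k/4-O(1)$ for induced paths and cycles. With standard facts about random graphs, it yields $\Theta(k/\sqrt{\log k})$ for almost all patterns.

These reductions draw their hardness from the core of $G$ or of $\overline G$, so they cannot pass $\sqrt k$ in general. If $G$ is a disjoint union of $\sqrt k$ cliques of order $\sqrt k$, both cores have only $\sqrt k$ vertices.

Manurangsi, Rubinstein and Schramm [14] proved an $n^{\Omega(k)}$ lower bound for all patterns under an average-case assumption, the Strongish Planted Clique Hypothesis. To our knowledge, no such bound was known from the worst-case hardness of cliques, and none was known unconditionally for constant-depth circuits.

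Reductions from cliques have usually been turned into time bounds through the Exponential Time Hypothesis. A recent preprint [17] announces that this hypothesis is false. Our results use neither the hypothesis nor that preprint.

### 1.2 Our findings

We write $K_r\le G$ if finding an $r$-clique in an $n$-vertex graph reduces to finding an induced $G$ in a host with at most $kn$ vertices. Each adjacency of that host may depend on only one adjacency of the input (see Definition 10). Table 1 summarizes our results.

| Patterns | Quantity | Earlier lower bound | This paper |
|---|---|---|---|
| All | Order of a clique that reduces to $G$ | $k^{1/2-o(1)}$ | $k/16-O(\log^2k)$ |
| Almost all | Order of a clique that reduces to $G$ | $\Omega(k/\sqrt{\log k})$ | $k/2-O(\log^2k)$ |
| All | Exponent of constant-depth circuit size | $k^{1/2-o(1)}$ | $k/65$, for large $k$ |

*Table 1: Hardness of finding an induced pattern on $k$ vertices.*

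**Theorem 1.** *Let $G$ be any graph on $k$ vertices. Then $K_r\le G$ for every integer $r$ with $2\le r\le k/16-7\log^2k$.*

**Theorem 2.** *Let $G$ be a uniformly random graph on $k$ vertices. With probability $1-o(1)$, we have $K_r\le G$ for every integer $r$ with $2\le r\le k/2-21\log^2k$.*

These bounds are meant for large $k$. For small patterns, and for particular families such as paths, the bounds of [7, 8] can be stronger.

**Split width.** A natural reduction replaces vertices of the pattern by $n$ copies each and edits the edges between copies to encode a clique instance. Two things can go wrong:

- An induced copy of $G$ may fold into a few of the enlarged parts and ignore the rest.
- Even if it meets every part, the edits may produce a copy of $G$ in an unintended arrangement.

To prevent folding, we enlarge two disjoint sets $X$ and $Y$ and edit only the edges between them. The host then has few distinct neighborhoods inside each side. We choose $X$ and $Y$ so that $G$ cannot be placed using fewer of these neighborhoods. The number of neighborhoods forced on each side is the *split width* $\mathsf{sw}(G)$ (see Definition 9).

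To prevent rearrangement, we use the fact that $G$ has only $2^{O(k\log k)}$ arrangements, while there can be $\Theta(k^2)$ pairs of parts. After fixing $O(k\log k)$ pairs, we can use all the others as constraints, whether they are edges or non-edges of $G$.

**Theorem 3.** *Let $G$ be a graph on $k$ vertices. Then $K_r\le G$ for every integer $r$ with $2\le r\le \mathsf{sw}(G)-6\log^2k$.*

Split width can be small. For example, it is at most $1$ for every bipartite graph. However, it cannot be small for both a graph and its complement.

**Theorem 4.** *For every graph $G$ on $k$ vertices, $\max\{\mathsf{sw}(G),\mathsf{sw}(\overline G)\}\ge k/16-1/2$.*

**Running times and circuits.** Let $\alpha(G)$ be the infimum of all $c\ge2$ such that an induced $G$ can be detected in $O(n^c)$ time. Define $\beta(G)$ in the same way for $O((n+m)^c)$ time, and $\alpha_0(G)$ for $O(n^c)$ time with constant space.

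**Theorem 5.** *For all sufficiently large $k$ and every graph $G$ on $k$ vertices,*

$$\frac{\alpha(K_k)}{17}\le\alpha(G)\le\alpha(K_k),\qquad \frac{\alpha(K_k)}{34}\le\beta(G)\le\alpha(K_k),\qquad \frac{\alpha_0(K_k)}{17}\le\alpha_0(G)\le\alpha_0(K_k).$$

This theorem needs no complexity assumption. If cliques require $n^{\Omega(k)}$ time, then every pattern requires $(n+m)^{\Omega(k)}$ time. In that case, the linear growth of the exponent in the algorithm of [10] for $\overline{P_k}$ is unavoidable for every family of patterns. In the other direction, if one infinite family of patterns has exponent $o(k)$, then all patterns do (see Remark 19).

For circuits, we get a lower bound outright.

**Theorem 6.** *For all sufficiently large $k$ and every graph $G$ on $k$ vertices, no family of constant-depth, unbounded fan-in circuits of size $O(n^{k/65})$ detects an induced $G$.*

Exhaustive search gives such circuits of size $O(n^k)$. So the optimal exponent for constant-depth circuits is $\Theta(k)$ for every pattern.

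### 1.3 Related work

Chen, Thurley and Weyer [5] proved that induced subgraph detection is W[1]-hard for every infinite recursively enumerable class of patterns. That result does not determine the growth of the exponent. For *counting* induced copies, hardness for all patterns follows from the homomorphism expansion of Curticapean, Dell and Marx [6]. Their argument recovers terms of a linear combination from exact counts, and it does not apply to detection.

Our proof uses several known ideas. Replacing pattern vertices by sets of copies is standard, as is encoding a clique through a clique minor [7, 8, 15]. Keeping part of the pattern unenlarged resembles the frames of Chen, Grohe and Lin [4]. Our count of neighborhoods is a variant of Lampis's neighborhood diversity [12]. Lemma 12 strengthens the familiar halving argument for identifying a binary vector from a few coordinates [11, 13]. What we add is the two extremal choices in Section 3 and the bound in Theorem 4.

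## 2 Preliminaries

All graphs are finite and simple. We write $[n]=\{1,\dots,n\}$, and $N(u)$ for the set of neighbors of $u$.

**Definition 7.** Let $X\subseteq V(G)$. Two vertices $u,v\in X$ are *twins in $X$* if $N(u)\cap X=N(v)\cap X$. This is an equivalence relation, and its classes are the *twin classes of $X$*. Their number is the *diversity* $\mathsf{div}(X)$, with $\mathsf{div}(\emptyset)=0$. We add the graph as a subscript when necessary.

Twins are never adjacent, because no vertex is its own neighbor.

**Definition 8.** A *split* of a $k$-vertex graph $G$ is a pair $(X,Y)$ of disjoint, possibly empty, subsets of $V(G)$. Its *signature* is

$$(f,a,b)=\bigl(k-|X|-|Y|,\ \mathsf{div}(X),\ \mathsf{div}(Y)\bigr).$$

The split is *critical* if no split of $G$ has a signature $(f',a',b')\ne(f,a,b)$ with $f'\le f$, $a'\le a$ and $b'\le b$.

There are finitely many signatures. So for every split, some critical split has a signature that is at most as large in each coordinate.

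**Definition 9.** The *split width* $\mathsf{sw}(G)$ is the maximum of $\min\{\mathsf{div}(X),\mathsf{div}(Y)\}$ over all critical splits $(X,Y)$ of $G$.

For example, every set $X$ in $K_k$ has diversity $|X|$, so $\mathsf{sw}(K_k)=\lfloor k/2\rfloor$. A bipartite graph has a split with signature at most $(0,1,1)$, so its split width is at most $1$.

The following notion of reduction is usually called a projection.

**Definition 10.** Let $G$ have $k$ vertices and let $r\ge2$. We write $K_r\le G$ if, for every $n$, each graph $F$ on $[n]$ can be mapped to a graph $H$ such that:

- The set $V(H)$ depends only on $n$ and has at most $kn$ elements.
- Each entry of the adjacency matrix of $H$ is a constant, a fixed entry of the adjacency matrix of $F$, or the negation of such an entry. The rule for an entry can be computed in constant time and space.
- The graph $F$ has an $r$-clique if and only if $H$ has an induced $G$.

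Complementing $H$ shows that $K_r\le G$ holds if and only if $K_r\le\overline G$ does.

**Lemma 11.** *Let $X\subseteq V(G)$.*

1. *If $X'\subseteq X$, then $\mathsf{div}(X')\le\mathsf{div}(X)$.*
2. *For every vertex $v$, we have $\mathsf{div}(X\cup\{v\})\le2\,\mathsf{div}(X)+1$.*
3. *We have $|X|\le\mathsf{div}_G(X)+\mathsf{div}_{\overline G}(X)$.*

*Proof.* For (1), two vertices of $X'$ that are twins in $X$ are also twins in $X'$. For (2), adjacency to $v$ divides each twin class into at most two parts, and $v$ adds at most one more class.

For (3), suppose that $u\in X$ has a twin $v\ne u$ with respect to $G$ and a twin $w\ne u$ with respect to $\overline G$. Then $uv\notin E(G)$ and $uw\in E(G)$, so $v\ne w$. Since $u$ and $v$ are twins in $G$, we get $vw\in E(G)$. Since $u$ and $w$ are twins in $\overline G$, we get $vw\in E(\overline G)$, a contradiction. Hence each vertex of $X$ forms a class by itself in at least one of the two graphs. ∎

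### 2.1 Representation of graphs

For $\alpha$, $\alpha_0$ and circuits, the host is given by its adjacency matrix. For $\alpha_0$, the matrix is read-only and the algorithm has a constant number of working words. For $\beta$, the host is given by adjacency lists. The two representations can be converted into each other in $\widetilde O(n^2)$ time. Since $n\le n+m\le n^2$,

$$\beta(G)\le\alpha(G)\le2\beta(G).\tag{1}$$

## 3 Split width and cliques

This section builds the reduction. Its main result is the following.

**Theorem 3 (restated).** *Let $G$ be a graph on $k$ vertices. Then $K_r\le G$ for every integer $r$ with $2\le r\le \mathsf{sw}(G)-6\log^2k$.*

We need two lemmas. The first orders a family of binary vectors so that moving further away from a vector $Z$ never leads from above $Z$ to below it, provided a few coordinates are left alone. For vectors $Z$ and $Z'$, let $D(Z,Z')$ be the set of coordinates where they differ.

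**Lemma 12.** *Let $E$ be a finite set and let $\mathcal Z\subseteq\{0,1\}^E$ be nonempty. There are a linear order $\preceq$ on $\mathcal Z$ and, for each $Z\in\mathcal Z$, a set $U(Z)\subseteq E$ with $|U(Z)|\le\log|\mathcal Z|$ such that the following holds. If $Z,Z',Z''\in\mathcal Z$ satisfy*

$$Z\preceq Z'\qquad\text{and}\qquad D(Z,Z'')=D(Z,Z')\cup B\ \text{ for some } B\subseteq E\setminus U(Z),$$

*then $Z\preceq Z''$.*

*Proof.* Order $E$ arbitrarily and read the vectors as strings. For each proper prefix $w$ of a member of $\mathcal Z$, choose a *majority bit*: a bit that follows $w$ in at least half of the members that begin with $w$.

Given two distinct members with longest common prefix $w$, put first the one that continues with the majority bit of $w$. This is a linear order. It is the left-to-right order of the leaves of the prefix tree of $\mathcal Z$, drawn with each majority branch on the left.

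Let $U(Z)$ be the set of coordinates at which $Z$ does not take the majority bit of its preceding prefix. As we read $Z$, each such coordinate at least halves the number of members that agree with $Z$ so far. One member remains at the end, so $|U(Z)|\le\log|\mathcal Z|$.

Now let $Z,Z',Z''$ and $B$ be as in the statement, and suppose that $Z''\prec Z$. Let $e$ be the first coordinate in $D(Z,Z'')$. At $e$, the vector $Z''$ takes the majority bit and $Z$ does not. So $e\in U(Z)$, which gives $e\notin B$ and therefore $e\in D(Z,Z')$. Since $D(Z,Z')\subseteq D(Z,Z'')$, the coordinate $e$ is also the first one in $D(Z,Z')$. Thus $Z'\prec Z$, a contradiction. ∎

The second lemma finds a large clique minor in a complete bipartite graph from which a few edges have been removed.

**Lemma 13.** *Let $d,k\ge2$, and let $U\subseteq[d]\times[d]$ satisfy $|U|\le2d\log k$. There are a permutation $\pi$ of $[d]$ and a set $I\subseteq[d]$ with $|I|\ge d-6\log^2k$ such that:*

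1. *For each $i\in I$, we have $(i,\pi(i))\notin U$.*
2. *For distinct $i,j\in I$, at least one of $(i,\pi(j))$ and $(j,\pi(i))$ is not in $U$.*

*Proof.* Choose $\pi$ uniformly at random. The expected number of $i\in[d]$ that violate (1) is $|U|/d\le2\log k$.

A pair $\{i,j\}$ violates (2) when $U$ contains two elements $(i,p)$ and $(j,q)$ with $\pi(j)=p$ and $\pi(i)=q$. For two given elements of $U$, this has probability at most $1/(d(d-1))$. So the expected number of violating pairs is at most

$$\frac{|U|^2}{2d(d-1)}\le\frac{2d}{d-1}\log^2k\le4\log^2k.$$

Hence some $\pi$ has at most $6\log^2k$ violations in total. Obtain $I$ from $[d]$ by deleting one index for each violation. ∎

*Proof of Theorem 3.* Put $d=\mathsf{sw}(G)$. The hypothesis gives $k\ge d\ge2$. Fix the signature $(f,a,b)$ of a critical split with $a,b\ge d$.

**Choosing an arrangement.** An *arrangement* is a tuple

$$S=(X_1,\dots,X_a;\ Y_1,\dots,Y_b)$$

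that lists, in some order, the twin classes of $X$ and the twin classes of $Y$, for some split $(X,Y)$ with signature $(f,a,b)$.

A *transversal* of $S$ is a tuple $(u_1,\dots,u_d;\,v_1,\dots,v_d)$ with $u_i\in X_i$ and $v_j\in Y_j$. Its *matrix* is the $d\times d$ binary matrix whose $(i,j)$ entry is $1$ exactly when $u_iv_j\in E(G)$.

Let $\mathcal Z$ be the set of matrices of all transversals of all arrangements. Each matrix is determined by $2d$ vertices of $G$, so $|\mathcal Z|\le k^{2d}$. Apply Lemma 12 to $\mathcal Z$, with $E=[d]\times[d]$.

For an arrangement $S$, let $\mathsf{low}(S)$ be the least matrix of a transversal of $S$. Choose $S$ so that $\mathsf{low}(S)$ is as large as possible, and put $Z^*=\mathsf{low}(S)$. This choice has two consequences:

- **(A)** Every transversal of $S$ has a matrix $Z'\succeq Z^*$.
- **(B)** Every arrangement has a transversal with a matrix $Z''\preceq Z^*$.

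From now on, $X_i$ and $Y_j$ are the classes of this arrangement $S$, and $X$ and $Y$ are their respective unions. Let $R=V(G)\setminus(X\cup Y)$, so $|R|=f$.

Put $U=U(Z^*)$. Then $|U|\le2d\log k$. Take $\pi$ and $I$ from Lemma 13, and discard elements of $I$ until $|I|=r$. All these choices depend only on $G$ and $r$.

**The constraints.** Let $F$ be a graph on $[n]$. Call a position $(i,\pi(j))$ *active* if $i,j\in I$ and $(i,\pi(j))\notin U$. A pair of values $(x,y)\in[n]^2$ *fails* at this active position if

- $i=j$ and $x\ne y$, or
- $i\ne j$ and $xy\notin E(F)$, which includes the case $x=y$.

No pair of values fails at any other position.

**The host.** The vertex set of $H$ is

$$R\ \cup\ \bigl((X\cup Y)\times[n]\bigr).$$

The *shadow* of a vertex $(u,x)$ is $u$, and each vertex of $R$ is its own shadow. Two vertices of $H$ are adjacent exactly when their shadows are adjacent in $G$, with one exception:

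> If $u\in X_i$ and $v\in Y_j$, and $(x,y)$ fails at position $(i,j)$, then $(u,x)$ and $(v,y)$ are adjacent exactly when $Z^*_{ij}=0$.

So a failed constraint forces the adjacency to disagree with $Z^*$.

The host has at most $kn$ vertices. Each of its adjacencies depends on at most one adjacency of $F$, by a rule that is computable in constant time and space. It remains to prove the equivalence in Definition 10.

**Claim 14.** *If $F$ has an $r$-clique, then $H$ has an induced $G$.*

*Proof.* Let $(x_i)_{i\in I}$ list the vertices of the clique. For $i\in I$, give the value $x_i$ to every vertex of $X_i$ and of $Y_{\pi(i)}$. Give the value $1$ to all remaining vertices of $X\cup Y$.

Map each $u\in X\cup Y$ to the pair consisting of $u$ and its value, and map each vertex of $R$ to itself. No constraint fails on these values, so the exception never applies between two images. The map is therefore an induced embedding. ◁

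For the converse, let $\phi$ be an induced embedding of $G$ in $H$. Define

$$X_i'=\phi^{-1}(X_i\times[n])\quad(i\in[a]),\qquad Y_j'=\phi^{-1}(Y_j\times[n])\quad(j\in[b]).$$

**Claim 15.** *The tuple $S'=(X'_1,\dots,X'_a;\ Y'_1,\dots,Y'_b)$ is an arrangement.*

*Proof.* Let $X'$ be the union of the $X'_i$ and $Y'$ the union of the $Y'_j$. These two sets are disjoint, so they form a split. Let $(f',a',b')$ be its signature.

The map $\phi$ sends the vertices outside $X'\cup Y'$ one-to-one into $R$. Hence $f'\le f$.

The exception never applies inside $X\times[n]$. So all vertices of $X_i\times[n]$ have the same neighbors in $X\times[n]$. Since $\phi$ is an induced embedding, all vertices of $X'_i$ are twins in $X'$. It follows that

$$a'\le|\{i: X_i'\ne\emptyset\}|\le a.$$

In the same way, $b'\le b$.

The signature $(f,a,b)$ belongs to a critical split, so $(f',a',b')=(f,a,b)$. Thus $X'$ has exactly $a$ twin classes, and it is the union of the $a$ sets $X'_i$, each lying within one class. These sets must be exactly the twin classes of $X'$. The same argument applies to $Y'$. ◁

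By Claim 15 and (B), the arrangement $S'$ has a transversal $(u'_1,\dots,u'_d;\,v'_1,\dots,v'_d)$ whose matrix $Z''$ satisfies $Z''\preceq Z^*$. Write

$$\phi(u_i')=(u_i,x_i),\qquad \phi(v_j')=(v_j,y_j).$$

The shadows $(u_1,\dots,u_d;\,v_1,\dots,v_d)$ form a transversal of $S$. By (A), its matrix $Z'$ satisfies $Z^*\preceq Z'$.

Let $B$ be the set of positions $(i,j)$ at which $(x_i,y_j)$ fails. Only active positions can lie in $B$, so $B\cap U=\emptyset$.

Since $\phi$ is an induced embedding, $Z''_{ij}$ records whether $(u_i,x_i)$ and $(v_j,y_j)$ are adjacent in $H$. By the definition of $H$, the matrix $Z''$ agrees with $Z'$ outside $B$ and disagrees with $Z^*$ on all of $B$. That is,

$$D(Z^*,Z'')=D(Z^*,Z')\cup B.$$

Lemma 12 now gives $Z^*\preceq Z''$. Therefore $Z''=Z^*$, and so $B=\emptyset$. No constraint fails.

For $i\in I$, the position $(i,\pi(i))$ is active, so $y_{\pi(i)}=x_i$. For distinct $i,j\in I$, at least one of $(i,\pi(j))$ and $(j,\pi(i))$ is active. In either case we obtain $x_ix_j\in E(F)$. Hence the vertices $x_i$ with $i\in I$ form an $r$-clique in $F$. ∎

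## 4 Split width of patterns

We now show that Theorem 3 applies, with a linear bound, to every pattern or to its complement.

**Theorem 4 (restated).** *For every graph $G$ on $k$ vertices, $\max\{\mathsf{sw}(G),\mathsf{sw}(\overline G)\}\ge k/16-1/2$.*

*Proof.* Put $s=\lfloor(k-1)/8\rfloor$, so that $k/8-1\le s<k/8$. Call a split *small* if both of its sets have diversity at most $s$.

We first show that $G$ and $\overline G$ cannot both have a small split that covers all vertices. Suppose that $(A_1,A_2)$ is such a split of $G$ and $(B_1,B_2)$ is such a split of $\overline G$. By parts (1) and (3) of Lemma 11,

$$|A_i\cap B_j|\le\mathsf{div}_G(A_i)+\mathsf{div}_{\overline G}(B_j)\le2s.$$

The four intersections cover $V(G)$, so $k\le8s$, a contradiction.

By symmetry, assume that no small split of $G$ covers all vertices. Small splits exist, since $(\emptyset,\emptyset)$ is one. Among them, choose $(X,Y)$ with signature $(f,a,b)$ so that $f$ is minimum and, subject to this, $a+b$ is minimum. Any split whose signature is at most $(f,a,b)$ in each coordinate is also small. So $(X,Y)$ is critical.

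Since $f\ge1$, there is a vertex $v\notin X\cup Y$. By the minimality of $f$, the split $(X\cup\{v\},Y)$ is not small. Part (2) of Lemma 11 gives

$$2a+1\ge\mathsf{div}(X\cup\{v\})\ge s+1.$$

Hence $a\ge s/2$. Adding $v$ to $Y$ instead gives $b\ge s/2$. Therefore $\mathsf{sw}(G)\ge s/2\ge k/16-1/2$. ∎

*Proof of Theorem 1.* By Theorem 4, one of $G$ and $\overline G$ has split width at least $k/16-1/2$. The hypothesis on $r$ forces $k\ge2$, so

$$r\le k/16-7\log^2k\le(k/16-1/2)-6\log^2k.$$

Theorem 3 gives $K_r\le G$ or $K_r\le\overline G$, and these two statements are equivalent. ∎

### 4.1 Split width of random patterns

Split width is at most $k/2$, because the two sets of a split are disjoint. It is close to this maximum whenever induced subgraphs contain few twins. Define

$$\lambda(G)=\max_{X\subseteq V(G)}\bigl(|X|-\mathsf{div}(X)\bigr).$$

**Proposition 16.** *For every graph $G$ on $k$ vertices, $\mathsf{sw}(G)\ge\lfloor k/2\rfloor-2\lambda(G)$.*

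*Proof.* Put $h=\lfloor k/2\rfloor$ and $\lambda=\lambda(G)$. Any two disjoint sets of size $h$ form a split with signature at most $(k-2h,h,h)$. So some critical split $(X,Y)$ also has signature at most $(k-2h,h,h)$.

For this split, $|X|+|Y|\ge2h$ and $|Y|\le\mathsf{div}(Y)+\lambda\le h+\lambda$. Hence

$$\mathsf{div}(X)\ge|X|-\lambda\ge h-2\lambda.$$

The bound for $Y$ is symmetric. ∎

**Lemma 17.** *A uniformly random graph $G$ on $k$ vertices satisfies $\lambda(G)\le4\log k+3$ with probability $1-o(1)$.*

*Proof.* Put $t=\lceil2\log k\rceil+1$, and suppose that $|X|-\mathsf{div}(X)\ge2t$ for some $X$. A twin class of size $q$ contains at least $(q-1)/2$ disjoint pairs. So $X$ contains $t$ disjoint pairs of twins.

Between any two of these pairs, either all four possible edges are present or all four are absent. For $t$ fixed disjoint pairs of vertices, this has probability $8^{-t(t-1)/2}\le k^{-3t}$. There are at most $k^{2t}$ choices of the pairs. So, with probability at least $1-k^{-t}$, we have $\lambda(G)\le2t-1\le4\log k+3$. ∎

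*Proof of Theorem 2.* By Proposition 16 and Lemma 17, with probability $1-o(1)$,

$$\mathsf{sw}(G)\ge k/2-8\log k-13/2\ge k/2-15\log^2k.$$

Now apply Theorem 3. ∎

### 4.2 Consequences for algorithms and circuits

The two reductions in the next lemma go back to Nešetřil and Poljak [16]. We include them to check the constant-space case.

**Lemma 18.** *Let $\gamma$ be either $\alpha$ or $\alpha_0$.*

1. *For every graph $G$ on $k\ge2$ vertices, $\gamma(G)\le\gamma(K_k)$.*
2. *If $r\ge2$ and $k\le qr$ for an integer $q$, then $\gamma(K_k)\le q\,\gamma(K_r)$.*

*Proof.* For (1), form a graph on $V(G)\times V(H)$. Join $(u,x)$ and $(v,y)$ when $u\ne v$, $x\ne y$, and the statements $uv\in E(G)$ and $xy\in E(H)$ are both true or both false. The $k$-cliques of this graph are exactly the induced embeddings of $G$ in $H$.

For (2), first add $qr-k$ universal vertices to the input graph. Then form a graph whose vertices are the $q$-tuples of vertices. Join two tuples when their $2q$ entries are distinct and pairwise adjacent. This graph has $O(n^q)$ vertices. It has an $r$-clique exactly when the original graph has a $k$-clique.

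In both constructions, an adjacency query takes constant time and space. So an algorithm for the new instance can be simulated without writing that instance down. ∎

*Proof of Theorem 5.* Put $r=\lceil k/17\rceil$. For large $k$, we have $2\le r\le k/16-7\log^2k$, so $K_r\le G$ by Theorem 1. The host has $O(n)$ vertices, and its adjacency queries take constant time and space. Hence $\gamma(K_r)\le\gamma(G)$ for $\gamma\in\{\alpha,\alpha_0\}$. Lemma 18 now gives

$$\gamma(G)\le\gamma(K_k)\le17\,\gamma(K_r)\le17\,\gamma(G).$$

The bounds for $\beta$ follow from inequality (1) in Section 2.1. ∎

**Remark 19.** Suppose that patterns $G_1,G_2,\dots$ have orders $k_i\to\infty$ and satisfy $\alpha(G_i)=o(k_i)$. By Theorem 5, $\alpha(K_{k_i})=o(k_i)$. By Lemma 18, $\alpha(K_k)\le\lceil k/k_i\rceil\,\alpha(K_{k_i})$ for every $k$ and all large $i$. Letting first $k$ and then $i$ grow gives $\alpha(K_k)=o(k)$. So all patterns then have exponent $o(k)$.

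**Remark 20.** If $G$ has no isolated vertex, adding isolated vertices to a host does not change the answer. Adding $n^2$ of them leaves fewer edges than vertices. So, for such patterns, the lower bound on $\beta(G)$ holds even when hosts are restricted to $m\le n$.

*Proof of Theorem 6.* We use Rossman's theorem [18]: for every fixed $r\ge3$, constant-depth, unbounded fan-in circuits that detect an $r$-clique in $n$-vertex graphs must have size $\omega(n^{r/4})$.

Put $r=\lfloor k/16-7\log^2k\rfloor$. For large $k$, we have $r/4\ge k/65\ge2$. Suppose that constant-depth circuits of size $O(n^{k/65})$ detect an induced $G$. By Theorem 1, substituting constants, input variables and negated input variables for their inputs gives circuits that detect an $r$-clique. The new circuits have constant depth and size

$$O\bigl((kn)^{k/65}+n^2\bigr)=O(n^{r/4}).$$

This contradicts Rossman's theorem. ∎

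**Remark 21.** We do not determine the best constant in Theorem 1. Theorem 3 cannot give more than $k/2$, and Theorem 2 reaches this limit asymptotically for almost all patterns. We leave open whether every $k$-vertex pattern is as hard as a clique on $(1-o(1))k$ vertices.
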